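\documentclass{amsart}
\usepackage{amssymb}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\C{{\mathbb C}}
\def\F{{\mathbb F}}
\def\cG{{\mathcal G}}
\def\M{{\mathcal M}}
\def\X{{\mathcal X}}
\def\D{\Delta}
\def\G{\Gamma}
\def\Ghat{\widehat{\Gamma}}
\def\n{{\mathfrak n}}
\def\uu{{\mathfrak u}}
\def\Sp{{\mathrm{Sp}}}

\newcommand\Hom{\operatorname{Hom}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\End{\operatorname{End}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Out{\operatorname{Out}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{bigtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}

\title{Genus $g$ Mapping Class Groups are not $(g-1)$-K\"ahler}
\author{Claude}
\date{Autonomous unpublished manuscript}

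\begin{abstract}
Hain proved that genus $3$ mapping class groups are not K\"ahler. We show that
this is the first case of a theorem that holds in every genus $g\ge 3$: if the
fundamental group of a compact K\"ahler manifold has finite index in a genus $g$
mapping class group, then one of its homotopy groups $\pi_2,\dots,\pi_{g-2}$ has
infinite rank. We also generalize Hain's cubic relations to a Massey product of
degree $g-1$. This yields a version of the theorem for profinite completions and
for varieties in positive characteristic. Along the way, we show that extended
mapping class groups are not K\"ahler in any genus $\ge 3$.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Fix integers $g\ge 3$ and $n\ge 0$, a closed oriented surface $S$ of genus $g$,
and $n$ marked points on it. The isotopy classes of diffeomorphisms of $S$ that
fix each marked point form the {\em extended mapping class group} $\G_{g,n}^\pm$.
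Those that preserve the orientation form the {\em mapping class group}
$\G_{g,n}$. We omit $n$ when it is zero. The Dehn twists on separating curves
generate the Johnson subgroup $K_{g,n}$.

Hain \cite[Thm.~1]{hain:kahler} proved that a finite index subgroup of
$\G_{3,n}$ that contains $K_{3,n}$ is not a K\"ahler group, that is, not the
fundamental group of a compact K\"ahler manifold. Genus $2$ had been settled by
Veliche \cite{veliche}. Hain also showed that his obstruction, a cubic relation
in the relative completion, disappears when $g\ge 4$. Our purpose is to show that
an obstruction exists in every genus, and that it occurs in degree $g-1$.

For $k\ge 2$, call a group {\em $k$-K\"ahler} if it is the fundamental group of
a compact K\"ahler manifold $X$ for which $\pi_j(X)\otimes\Q$ is finite
dimensional whenever $2\le j<k$. Thus the $2$-K\"ahler groups are exactly the
K\"ahler groups.\footnote{Requiring these homotopy groups to vanish leads to the
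homotopical height of Biswas, Mj and Pancholi \cite{bmp}.}

\begin{bigtheorem}
\label{thm:main}
For all $g\ge 3$ and $n\ge 0$, no finite index subgroup of $\G_{g,n}$ is
$(g-1)$-K\"ahler.
\end{bigtheorem}

The case $g=3$ contains Hain's theorem. In genus $4$, the assertion is that a
compact K\"ahler manifold with such a fundamental group has $\pi_2$ of infinite
rank.

The theorem distinguishes $\G_g$ from $\Sp_g(\Z)$ in every genus. Indeed, the
principal congruence subgroups of $\Sp_g(\Z)$ of level $\ge 3$ {\em are}
$(g-1)$-K\"ahler. The Satake boundary of the corresponding Siegel modular variety
has codimension $g$, so a general linear section of dimension $g-1$ is compact,
and the Lefschetz theorem of Goresky and MacPherson \cite{smt} applies to it.

Theorem~\ref{thm:main} is deduced from a statement about homomorphisms. Its proof
combines the harmonic maps of Daskalopoulos and Mese \cite{dm} with theorems of
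Diaz \cite{diaz} and Harer \cite{harer}.

\begin{bigtheorem}
\label{thm:betti}
Suppose that $X$ is a compact K\"ahler manifold and that the image of $\phi:
\pi_1(X)\to\G_g$ has finite index. If $X_\phi$ is the covering of $X$ with
fundamental group $\ker\phi$, then $H_j(X_\phi,\Q)$ is infinite dimensional for
some $j\le g-2$.
\end{bigtheorem}

The same methods decide the K\"ahler question, in every genus, for subgroups
that do not preserve the orientation. This case is much easier than that of
$\G_{g,n}$.

\begin{bigtheorem}
\label{thm:extended}
No finite index subgroup of $\G_{g,n}^\pm$ that contains an orientation
reversing class is K\"ahler. In particular, $\Out\pi_1(S)$ and $\Aut\pi_1(S)$ are
not K\"ahler.
\end{bigtheorem}

The second half of the paper is independent of the first. In it we find what
becomes of Hain's cubic relations in higher genus. Set $H=H_1(S,\Q)$. Denote the
fundamental weights of $\Sp(H)$ by $\lambda_1,\dots,\lambda_g$ and the
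irreducible module of highest weight $\lambda$ by $V(\lambda)$. Given a
homomorphism $\pi_1(X)\to\Sp(H)$, call a class in $H^k(X,V)$ {\em decomposable}
if it lies in the sum of the images of the cup products
$$
H^1(X,V_1)\otimes\dots\otimes H^1(X,V_k)\to H^k(X,V),
$$
taken over all maps $V_1\otimes\dots\otimes V_k\to V$ of finite dimensional
$\Sp(H)$-modules. We use the same terminology for the cohomology of groups.

\begin{bigtheorem}
\label{thm:massey}
For each $g\ge 3$ there is a class
$$
\xi\in H^{g-1}\big(\G_g,V((g-1)\lambda_2+\lambda_g)\big)
$$
with the following properties.
\begin{enumerate}
\item Its pullback to a finite index subgroup of $\G_{g,n}$ is never
decomposable.
\item If $X$ is a compact K\"ahler manifold and $\pi_1(X)\to\G_g$ has Zariski
dense image in $\Sp(H)$, then the pullback of $\xi$ to $X$ is decomposable.
\end{enumerate}
\end{bigtheorem}

When $g=3$, the coefficient module is $V(2\lambda_2+\lambda_3)$, the largest of
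the modules of cubic relations in \cite{hain:kahler}. The class $\xi$ extends to
the profinite completion, which is denoted by a hat. So it also applies where no
harmonic map to Teichm\"uller space is available.

\begin{bigtheorem}
\label{thm:profinite}
Suppose that $\G$ has finite index in $\G_{g,n}$, that $\ell$ is a prime number,
and that either
\begin{enumerate}
\item $X$ is a compact K\"ahler manifold with $\widehat{\pi_1(X)}\cong\Ghat$, or
\item $\G$ contains $K_{g,n}$, and $X$ is a smooth projective variety over
$\overline{\F}_p$, $p\ne\ell$, whose \'etale fundamental group is isomorphic to
$\Ghat$.
\end{enumerate}
Then $\varinjlim H^j(X',\F_\ell)\ne 0$ for some $j$ with $2\le j\le g-2$, where
$X'$ runs through the pointed connected finite unramified coverings of $X$. In
particular, no such $X$ exists when $g=3$.
\end{bigtheorem}

These results fall short of the statement one would most like to have. We do not
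decide whether $\G_{g,n}$ is K\"ahler when $g\ge 4$, and we do not prove that the
bound in Theorem~\ref{thm:main} is optimal in that range. The final section
discusses what remains.

\section{Preliminaries}

This section collects the results that we use. Manifolds are connected, and
homology has rational coefficients unless others are indicated.

\subsection{Moduli spaces}
\label{sec:moduli}

Teichm\"uller space $\X_g$ is a contractible Stein manifold. Its Weil--Petersson
metric is K\"ahler and has negative sectional curvature, and its K\"ahler form
represents a positive multiple of the class $\kappa_1\in H^2(\G_g)$
\cite{wolpert}.

Suppose that $\D$ is a torsion free subgroup of finite index in $\G_g$. Set
$\M_\D=\D\backslash\X_g$. This is a smooth quasi-projective variety. We need three
facts about it.

\begin{theorem}[Diaz \cite{diaz}]
Every compact subvariety of $\M_\D$ has dimension $\le g-2$.
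\end{theorem}

\begin{theorem}[Harer \cite{harer}]
The group $H^j(\D,\Q\D)$ vanishes when $j\ne 4g-5$.
\end{theorem}

\begin{theorem}[{Daskalopoulos--Mese \cite[Cor.~1.3]{dm}}]
\label{thm:dm}
If $X$ is a compact K\"ahler manifold, then every surjection $\pi_1(X)\to\D$ is
induced by a map $u:X\to\M_\D$ that is pluriharmonic for the Weil--Petersson
metric. If $u$ has real rank $\ge 3$ at some point, then it is holomorphic or
anti-holomorphic.
\end{theorem}

The cited result asks that the image contain two independent pseudo-Anosov
classes and that there be an equivariant map of finite energy. The first
condition holds as $\D$ has finite index, and the second as $X$ is compact.

\subsection{Twisted Hodge theory}
\label{sec:hodge}

Suppose that $X$ is a compact K\"ahler manifold and that $\pi_1(X)\to\Sp(H_\C)$
has Zariski dense image. For each $\Sp(H_\C)$-module $V$, denote the de~Rham
complex of the associated flat bundle by $(E^\bullet(X,V),D)$. Corlette's harmonic
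metric \cite{corlette} determines a second differential $D^c$, which anticommutes
with $D$. It is natural in $V$ and satisfies the Leibniz rule for tensor
products. By \cite[\S2]{simpson}, every cohomology class has a representative
that is killed by both $D$ and $D^c$. Moreover, the {\em $DD^c$-lemma} holds: a
form that is killed by both operators and lies in the image of one of them lies
in the image of $DD^c$.

\subsection{Unipotent extensions of $\Sp(H)$}
\label{sec:unipotent}

Suppose that $G=N\rtimes\Sp(H)$, where $N$ is a unipotent $\Q$-group with Lie
algebra $\n$. For each $\Sp(H)$-module $V$, the cohomology of $G$, computed with
polynomial cochains, is
$$
H^k(G,V)\cong[H^k(\n)\otimes V]^{\Sp(H)}.
$$
See \cite{hochschild}. So an equivariant cocycle $c:\Lambda^k\n\to V$ pulls back to
a cohomology class on each group that maps to $G$.

For a homomorphism $\pi_1(X)\to G(\C)$, where $X$ is a manifold, the pullback to
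$X$ has the following standard description (cf.\ \cite{hain:malcev}). Since $N$
is contractible, the flat $G$-bundle has a smooth reduction to $\Sp(H_\C)$. The
flat connection is then $D+\omega$, where $\omega\in E^1(X,\n_\C)$ satisfies
$D\omega+\frac12[\omega,\omega]=0$. The pullback is the class of
$c(\omega\wedge\dots\wedge\omega)/k!$.

In particular, if $\gamma_1,\dots,\gamma_k$ are commuting elements of $N$, then
the pullback of $c$ along the corresponding homomorphism $\Z^k\to G$ takes the
value
\begin{equation}
\label{eqn:torus}
\pm\, c(\log\gamma_1\wedge\dots\wedge\log\gamma_k)
\end{equation}
on the fundamental class.

\section{Maps from K\"ahler Groups onto Mapping Class Groups}

Here we supplement Theorem~\ref{thm:dm} by treating maps of low rank. The result
is of the kind proved by Jost and Yau \cite{jost-yau} and by Carlson and Toledo
\cite{carlson-toledo} for other targets.

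\begin{proposition}
\label{prop:dichotomy}
Suppose that $X$ is a compact K\"ahler manifold and that $\phi:\pi_1(X)\to\D$ is
a surjection onto a torsion free subgroup of finite index in $\G_g$. Then either
\begin{enumerate}
\item[(a)] $\phi$ is induced by a holomorphic or anti-holomorphic map
$X\to\M_\D$, or
\item[(b)] $\phi$ factors through $f_\ast:\pi_1(X)\to\pi_1(C)$, where $f$ is a
holomorphic map with connected fibers onto a compact Riemann surface $C$.
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that $m:=\dim_\C X\ge 2$. Let $u$ be the map of
Theorem~\ref{thm:dm} and $r$ its maximal rank. If $r\ge 3$, then (a) holds. If
$r\le 1$, then $u$ is constant or maps to a closed geodesic
\cite[Thm.~3]{sampson}. This is impossible as $\D$ is not cyclic. So suppose that
$r=2$.

We first show that $\ker u_\ast$ is a complex hyperplane at each point where $u$
has rank $2$. Since $u$ is pluriharmonic, $\nabla_{\overline{Z}}\,u_\ast W=0$ for
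holomorphic coordinate vector fields $Z,W$. Consequently, the curvature tensor of
$\M_\D$ satisfies
$$
R(u_\ast\overline{Z}_1,u_\ast\overline{Z}_2)\,u_\ast W=0.
$$
If $u_\ast T^{1,0}X$ were $2$-dimensional, it would be the complexification of
the real plane $u_\ast TX$, and this plane would have sectional curvature zero.
So $u_\ast T^{1,0}X$ is a line, which proves the claim.

The image of the locus where $u$ has rank $\le 1$ has Hausdorff dimension $\le 1$
\cite{sard}, while $u(X)$ contains a surface. So $u$ has constant rank $2$ near
some non-empty fiber. Let $F$ be a component of this fiber. Near each point of
$F$, the map $u$ is a submersion onto the germ of a surface. This germ is locally
constant along $F$, and therefore constant. By Ehresmann's theorem, $F$ has a
neighbourhood diffeomorphic to the product of $F$ with a disk, on whose slices
$F_t$ the map $u$ is constant. The $F_t$ are disjoint, connected, homologous
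complex hypersurfaces.

By a theorem of Totaro \cite{totaro}, in the form proved by Pereira
\cite{pereira}, any three disjoint connected divisors on $X$ with the same real
Chern class are contracted by a holomorphic map $f:X\to C$ with connected fibers
onto a curve. Apply this to three of the $F_t$. If $\omega_X$ and $\omega_C$ are
K\"ahler forms, the integral of $f^\ast\omega_C\wedge\omega_X^{m-2}$ over $F_t$ is
independent of $t$. It is therefore zero, and $f$ contracts every $F_t$.

Since the $F_t$ fill an open set, one of them is a smooth fiber of $f$. Thus
$\phi$ is trivial on the fundamental group of a smooth fiber, and so factors
through the orbifold fundamental group of the base of $f$. As $\D$ is torsion
free, it factors through $\pi_1(C)$.
\end{proof}

\section{Mapping Class Groups are not $(g-1)$-K\"ahler}

\subsection{Stein coverings}

The following lemma converts a bound on the dimension of a subvariety into
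infinitely generated homology. We continue to assume that $\D$ is a torsion free
subgroup of finite index in $\G_g$.

\begin{lemma}
\label{lem:stein}
Suppose that $f:X\to Y$ is a holomorphic map of a compact K\"ahler manifold onto
a projective variety of dimension $d$, where $2d<4g-5$. Suppose that $Y'\to Y$ is
a Galois covering with group $\D$ and that $Y'$ is Stein. If $X'=X\times_Y Y'$,
then $H_j(X')$ is infinite dimensional for some $j\le d$.
\end{lemma}

\begin{proof}
Suppose not. Denote the proper map $X'\to Y'$ by $f'$. The rational chain
complexes $C_\bullet(X')$ and $C_\bullet(Y')$ are complexes of free $\Q\D$-modules.
Since $X$ and $Y$ are finite complexes,
$$
H^k_c(X')=\Ext^k_{\Q\D}(C_\bullet(X'),\Q\D)
\text{ and }
H^k_c(Y')=\Ext^k_{\Q\D}(C_\bullet(Y'),\Q\D).
$$
Let $T$ be the canonical truncation of $C_\bullet(X')$ in degrees $\le d$. It is a
quotient complex whose total homology is finite dimensional. A Stein space of
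dimension $d$ has no homology in degrees $>d$ \cite{hamm}. So, in the derived
category of $\Q\D$-modules, $f'_\ast$ factors through $T$. It follows that
$f'^\ast$ factors:
\begin{equation}
\label{eqn:factor}
H^{2d}_c(Y')\to\Ext^{2d}_{\Q\D}(T,\Q\D)\to H^{2d}_c(X').
\end{equation}

If $A$ is a finite dimensional $\Q\D$-module, then $A^\ast\otimes\Q\D$ is free of
finite rank. Harer's theorem thus implies that
$$
\Ext^k_{\Q\D}(A,\Q\D)=H^k(\D,A^\ast\otimes\Q\D)=0 \text{ when } k<4g-5.
$$
Applying this to the homology groups of $T$, we see that the middle term of
(\ref{eqn:factor}) vanishes.

On the other hand, let $\mu$ be a non-negative, non-zero $2d$-form supported in a
small ball in the smooth locus of $Y'$. If $m=\dim_\C X$, then
$$
\int_{X'}f'^\ast\mu\wedge\omega_X^{m-d}>0,
$$
since the general fiber of $f'$ is a compact complex manifold of dimension $m-d$.
So $f'^\ast[\mu]\ne 0$ in $H^{2d}_c(X')$, a contradiction.
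\end{proof}

\subsection{Proof of Theorem~\ref{thm:betti}}

Choose a torsion free subgroup $\D$ of finite index in the image of $\phi$.
Replacing $X$ by the corresponding finite covering does not change $X_\phi$, so
we may apply Proposition~\ref{prop:dichotomy}.

In case (a), we may assume that the map $X\to\M_\D$ is holomorphic, by passing to
the conjugate complex structure on $X$ if necessary. Let $Y$ be its image and
$Y'$ the inverse image of $Y$ in $\X_g$. Being a closed analytic subset of
$\X_g$, the space $Y'$ is Stein. Diaz's theorem gives $d:=\dim Y\le g-2$.

In case (b), let $Y=C$ and let $Y'$ be the covering defined by $\pi_1(C)\to\D$.
This is an open Riemann surface, and so is Stein. Here $d=1\le g-2$.

In both cases $X'=X_\phi$ and $2d<4g-5$. The result follows from
Lemma~\ref{lem:stein}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

We prove a more precise statement. Together with Diaz's theorem, it implies
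Theorem~\ref{thm:main}.

\begin{theorem}
\label{thm:subvariety}
If a finite index subgroup of $\G_{g,n}$ is $k$-K\"ahler, then some $\M_\D$
contains a compact subvariety of dimension $\ge k$ whose fundamental group maps
onto $\D$.
\end{theorem}

\begin{proof}
Let $X$ be a manifold as in the definition of $k$-K\"ahler, and let
$\phi:\pi_1(X)\to\G_g$ forget the marked points. After passing to a finite
covering, we may assume that its image $\D$ is torsion free.

By Serre's form of the Hurewicz theorem, the universal covering of $X$ has finite
dimensional rational homology in degrees $<k$. The group $\ker\phi$ has finite
index in the pure braid group of $S$ on $n$ strands, and so has a finite
classifying space. The Cartan--Leray spectral sequence now implies that
$H_j(X_\phi)$ is finite dimensional for all $j<k$.

By Lemma~\ref{lem:stein}, the variety $Y$ in the preceding proof has dimension
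$\ge k$. Since $k\ge 2$, we are in case (a), and $Y$ is the required subvariety.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:extended}}

Suppose that such a subgroup is the fundamental group of a compact K\"ahler
manifold $X$ of dimension $m$. The level $3$ subgroup of $\G_g$ is torsion free
and normal in $\G_g^\pm$. Its inverse image defines a finite Galois covering
$X_0\to X$. The kernel of $\phi:\pi_1(X_0)\to\G_g$ is finitely generated, so
Lemma~\ref{lem:stein} rules out case (b) of Proposition~\ref{prop:dichotomy}.

Thus $\phi$ is induced by a non-constant map that is holomorphic or
anti-holomorphic. The class $\phi^\ast\kappa_1$ is therefore represented by a
non-zero semi-definite $(1,1)$-form, and
$$
\int_{X_0}\phi^\ast\kappa_1\wedge\omega_X^{m-1}\ne 0.
$$
Now $\kappa_1$ is the fiber integral of the square of the vertical Euler class,
so it changes sign when the orientation of $S$ is reversed. The deck
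transformation of $X_0$ given by an orientation reversing class thus changes the
sign of $\phi^\ast\kappa_1$. But it preserves $\omega_X$ and the orientation of
$X_0$. So the integral vanishes, a contradiction.

The last assertion follows from the Dehn--Nielsen--Baer theorem \cite{primer},
which identifies $\Out\pi_1(S)$ with $\G_g^\pm$ and $\Aut\pi_1(S)$ with
$\G_{g,1}^\pm$. \qed

\section{A Massey Product of Degree $g-1$}
\label{sec:massey}

In this section we prove Theorem~\ref{thm:massey}. The model for $\xi$ is the
class that obstructs the formality of the Heisenberg group of dimension $2g-3$
(cf.\ \cite{macinic}). We detect it on an abelian cycle. In genus $3$, this cycle
is the commuting pair used by Hain. In higher genus, we adjoin further bounding
pair maps, in the manner of Church and Farb \cite{church-farb}.

\subsection{Construction of the class}

Let $G$ be the quotient of the completion of $\G_g$ relative to $\G_g\to\Sp(H)$
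by the third term of the lower central series of its prounipotent radical. After
choosing a Levi subgroup, we have a homomorphism
$$
\G_g\to G(\Q),\qquad G=N\rtimes\Sp(H),
$$
which takes the Torelli group into $N$. The following facts are due to Johnson
\cite{johnson}, Morita \cite{morita} and Hain \cite{hain:torelli}. They are all
recalled in \cite[\S\S7--8]{hain:kahler}.

\begin{proposition}
\label{prop:two_step}
The Lie algebra of $N$ is $\n=\n_1\oplus\n_2$, where $\n_2=[\n,\n]$ is central,
$$
\n_1\cong(\Lambda^3H)/H\cong V(\lambda_3) \text{ and } \n_2\cong V(2\lambda_2).
$$
The logarithm of the Dehn twist on the boundary of a one-holed torus is a
non-zero element of $\n_2$. Suppose that two non-separating curves with homology
class $x$ bound a two-holed torus, and that $a,b$ is a symplectic pair carried by
it. Then the logarithm of the corresponding bounding pair map has $\n_1$
component $\pm\,x\wedge a\wedge b$.
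\end{proposition}

Fix a symplectic basis $a_1,\dots,a_g,b_1,\dots,b_g$ of $H$. Let $a_j$ have
weight $\epsilon_j$ and $b_j$ have weight $-\epsilon_j$, so that
$\lambda_k=\epsilon_1+\dots+\epsilon_k$. The pairing
$$
\langle u_1\wedge u_2\wedge u_3,\,v_1\wedge v_2\wedge v_3\rangle
=\det\big(\langle u_i,v_j\rangle\big)
$$
identifies $\n_1^\ast$ with the kernel of the contraction $\Lambda^3H\to H$. For
$3\le k\le g$, this kernel contains
$$
x_k=a_1\wedge a_2\wedge a_k \text{ and } y_k=a_1\wedge a_2\wedge b_k.
$$
Let $z$ be a highest weight vector of $\n_2^\ast$. Set
$$
\eta=z\wedge x_3\wedge\dots\wedge x_g\in\Lambda^{g-1}\n^\ast.
$$

\begin{lemma}
The cochain $\eta$ is a cocycle. It is a highest weight vector of weight
$(g-1)\lambda_2+\lambda_g$.
\end{lemma}

\begin{proof}
The $x_k$ are closed, and $dz\in\Lambda^2\n_1^\ast$ has weight
$2\epsilon_1+2\epsilon_2$. The coordinates of each weight of $\Lambda^3H$ lie in
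$\{0,\pm1\}$. So two such weights with sum $2\epsilon_1+2\epsilon_2$ must be
$\epsilon_1+\epsilon_2\pm\epsilon_k$ for some $k\ge 3$. These weight spaces are
spanned by $x_k$ and $y_k$. Thus $dz$ is a linear combination of the $x_k\wedge
y_k$, and
$$
d\eta=dz\wedge x_3\wedge\dots\wedge x_g=0.
$$
Each positive root vector kills $z$ and takes $x_k$ into the span of the $x_i$
with $3\le i<k$. It therefore kills $\eta$. The weight of $\eta$ is
$g\epsilon_1+g\epsilon_2+\epsilon_3+\dots+\epsilon_g$.
\end{proof}

Let $V$ be the dual of the $\Sp(H)$-module generated by $\eta$. It is isomorphic
to $V((g-1)\lambda_2+\lambda_g)$. Dualizing the inclusion of $V^\ast$, we obtain an
equivariant cocycle
$$
c:\Lambda^{g-1}\n\to\n_2\otimes\Lambda^{g-2}\n_1\to V.
$$
Define $\xi\in H^{g-1}(\G_g,V)$ to be its pullback, as in
Section~\ref{sec:unipotent}.

\subsection{An abelian cycle}

Cut $S$ along $g-1$ disjoint homologous curves $B_2,\dots,B_g$ into a cyclic
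chain of two-holed tori $S_2,\dots,S_g$. Number them so that $S_k$ is bounded by
$B_{k-1}$ and $B_k$ when $k\ge 3$. Let $A$ be a curve in $S_2$ that bounds a
one-holed torus in $S_2$. We may assume that this torus contains all of the
marked points. Denote the Dehn twist on a curve $B$ by $t_B$. The $g-1$ elements
$$
t_A \text{ and } p_k=t_{B_k}t_{B_{k-1}}^{-1}\quad(3\le k\le g)
$$
of $\G_{g,n}$ commute and act trivially on $H$.

Suppose that $\G$ has finite index in $\G_{g,n}$. Choose $e>0$ such that $\G$
contains the $e$th powers of these elements. These powers define a homomorphism
$\iota:\Z^{g-1}\to\G$.

\begin{lemma}
\label{lem:nonzero}
The class $\iota^\ast\xi$ is non-zero.
\end{lemma}

\begin{proof}
The module $V^\ast$ does not depend on the choice of symplectic basis. So we may
assume that the $B_k$ have homology class $b_1$ and that $S_k$ carries $a_k,b_k$.
By Proposition~\ref{prop:two_step}, the $\n_1$ component of $\log p_l$ is
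$\pm\,b_1\wedge a_l\wedge b_l$, and that of $\log t_A$ is zero. Therefore, for all
$s\in\Sp(H)$,
$$
(s\eta)(\log t_A\wedge\log p_3\wedge\dots\wedge\log p_g)=\pm\,P(s)Q(s),
$$
where
$$
P(s)=(sz)(\log t_A) \text{ and }
Q(s)=\det\big(\langle sx_k,\,b_1\wedge a_l\wedge b_l\rangle\big)_{3\le k,l\le g}.
$$
By (\ref{eqn:torus}), it suffices to show that the polynomial $PQ$ is non-zero.
Since $\Sp(H)$ is an irreducible variety, we may treat the factors separately.

The first is non-zero because $\n_2$ is irreducible and $\log t_A\ne 0$. For the
second, consider
$$
u_1=a_1,\quad u_2=a_2+\dots+a_g,\quad u_k=b_k-b_2\ \ (3\le k\le g).
$$
These vectors form a basis of a Lagrangian subspace, so there is an $s\in\Sp(H)$
with $sa_j=u_j$ for all $j$. For this $s$,
$$
\langle sx_k,\,b_1\wedge a_l\wedge b_l\rangle
=\begin{vmatrix}1&0&0\\0&0&1\\0&-\delta_{k,l}&0\end{vmatrix}=\delta_{k,l},
$$
so that $Q(s)=1$.
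\end{proof}

The next lemma uses a familiar property of the unit tangent bundle of a surface
(cf.\ \cite{putman}). Together with Lemma~\ref{lem:nonzero}, it proves the first
assertion of Theorem~\ref{thm:massey}.

\begin{lemma}
Every decomposable class in $H^{g-1}(\G,V)$ is killed by $\iota^\ast$.
\end{lemma}

\begin{proof}
The other side of $A$ is a surface of genus $g-1\ge 2$ without marked points. Let
$U$ be the unit tangent bundle of the closed surface obtained by capping it off.
Pushing the boundary circle around this surface defines a homomorphism
$\pi_1(U)\to\G_{g,n}$ \cite[\S4.2]{primer}. Its image acts trivially on $H$, and
it takes the class of the fiber to $t_A^{\pm1}$.

The inverse image $\Pi$ of $\G$ has finite index in $\pi_1(U)$. It is thus the
fundamental group of a circle bundle with non-zero Euler number, so the class of
the fiber vanishes in $H_1(\Pi,\Q)$. For each $\Sp(H)$-module $W$, an element of
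$H^1(\G,W)$ restricts to a homomorphism $\Pi\to W$. It therefore vanishes on
$t_A^e$.

Consequently, the pullback along $\iota$ of each class of degree $1$ comes from
the quotient $\Z^{g-2}$ of $\Z^{g-1}$ by its first factor. A product of $g-1$ such
classes is zero.
\end{proof}

\subsection{The class on a K\"ahler manifold}

The second assertion of Theorem~\ref{thm:massey} is a special case of the
following result. Its proof is a twisted form of the argument of Deligne,
Griffiths, Morgan and Sullivan \cite{dgms}. Note that it requires no rigidity
hypothesis.

\begin{proposition}
\label{prop:ddc}
Suppose that $X$ is a compact K\"ahler manifold and that $\pi_1(X)\to G(\C)$ is a
homomorphism with Zariski dense image in $\Sp(H_\C)$. Then the pullback of $c$ to
$H^{g-1}(X,V_\C)$ is decomposable.
\end{proposition}

\begin{proof}
Write the form $\omega$ of Section~\ref{sec:unipotent} as $\alpha+\beta$, where
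$\alpha$ takes values in $\n_1$ and $\beta$ in $\n_2$. Then
$$
D\alpha=0 \text{ and } D\beta=-\tfrac12[\alpha,\alpha].
$$
Up to a non-zero constant, the pullback of $c$ is represented by the closed form
$c(\beta\wedge\alpha^{g-2})$.

Changing the reduction of the bundle by $\exp h$, where $h$ is a section of
$\n_1$, changes $\alpha$ by $\pm Dh$. So we may assume that $D^c\alpha=0$. Then
$[\alpha,\alpha]$ is $D$-exact and $D^c$-closed. By the $DD^c$-lemma,
$D\beta=DD^cf$ for some section $f$ of $\n_2$. The form $\gamma=\beta-D^cf$ is
$D$-closed, and
$$
c(\beta\wedge\alpha^{g-2})
=c(\gamma\wedge\alpha^{g-2})+D^c\big(c(f\alpha^{g-2})\big).
$$
The last term is $D^c$-exact. It is also $D$-closed, as the other two terms are.
So it is $D$-exact, and the pullback of $c$ is a multiple of the decomposable
class $c([\gamma]\cup[\alpha]^{g-2})$.
\end{proof}

In genus $4$, this identifies an explicit quotient of the second homotopy group.

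\begin{corollary}
If the fundamental group $\G$ of a compact K\"ahler manifold $X$ has finite index
in $\G_{4,n}$, then there is a $\G$-equivariant surjection
$\pi_2(X)\otimes\Q\to V(3\lambda_2+\lambda_4)$.
\end{corollary}

\begin{proof}
Every class of degree $1$ on $X$ comes from $\G$. By Theorem~\ref{thm:massey},
the difference between $\xi$ and a suitable decomposable class is a non-zero
element of the kernel of the second map in the exact sequence
$$
\Hom_\G(\pi_2(X),V)\to H^3(\G,V)\to H^3(X,V).
$$
The result follows as $V$ is an irreducible $\G$-module.
\end{proof}

\section{Profinite Completions}

In this section we prove Theorem~\ref{thm:profinite}. Fix $\G$, $\ell$ and $X$ as
in its statement. All modules have coefficients in $\Q_\ell$, and the cohomology
of $\Ghat$ is continuous cohomology. Since the irreducible representations of
$\Sp(H)$ are defined over $\Q$, decomposability is unaffected by extending
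scalars.

The group $\G$ is finitely generated, its image in $\Sp(H)$ is integral, and
$N(\Q_\ell)$ is an increasing union of compact subgroups normalized by
$\Sp_g(\Z_\ell)$. So the image of $\G$ in $G(\Q_\ell)$ lies in a compact subgroup,
and we obtain a continuous homomorphism $\Ghat\to G(\Q_\ell)$. Polynomial cochains
are continuous. The cocycle $c$ therefore defines a class
$$
\hat\xi\in H^{g-1}(\Ghat,V)
$$
that restricts to $\xi$ on $\G$. By Theorem~\ref{thm:massey}, it is not
decomposable.

\begin{lemma}
\label{lem:profinite}
The image of $\hat\xi$ in $H^{g-1}(X,V)$ is decomposable.
\end{lemma}

\begin{proof}
In the K\"ahler case, choose an embedding $\Q_\ell\hookrightarrow\C$. The image of
$\pi_1(X)$ is dense in $\Ghat$, so that $\pi_1(X)\to\Ghat\to G(\C)$ has Zariski
dense image in $\Sp(H_\C)$. Now apply Proposition~\ref{prop:ddc}.

In characteristic $p$ we use weights instead, following Pridham \cite{pridham}.
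Extend scalars to $\overline{\Q}_\ell$. Choose a model of $X$ over a finite field
with a rational base point. Frobenius then acts on $\Ghat$ by an automorphism
$F$. Denote the representation of $\Ghat$ on $H$ by $\rho$.

Since $\G$ contains $K_{g,n}$, we have $H^1(\G,\End H)=0$
\cite[\S6.3]{hain:kahler}. The groups $\G$ and $\Ghat$ have the same first
cohomology with coefficients in a continuous representation. So each $\rho\circ
F^i$ restricts to an irreducible, infinitesimally rigid representation of $\G$.
Such representations are isolated points of the character variety, and so fall
into finitely many isomorphism classes. After enlarging the finite field, we may
thus assume that $\rho\circ F$ is conjugate to $\rho$. The conjugating matrix
normalizes $\Sp(H)$, and can be rescaled to lie in it.

This makes every $\Sp(H)$-module $W$ into a Weil sheaf. The sheaf $H$ is
irreducible with trivial determinant, and so is pure of weight $0$
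\cite[\S VII.2]{lafforgue}. The same is then true of every $W$, and $H^j(X,W)$ is
pure of weight $j$ \cite{weil2}.

Let $\cG$ be the continuous completion of $\Ghat$ relative to $\rho$, and $\uu$
the Lie algebra of its prounipotent radical. Then $F$ acts on $\cG$, and the maps
\begin{equation}
\label{eqn:comparison}
[H^j(\uu)\otimes W]^{\Sp(H)}=H^j(\cG,W)\to H^j(X,W)
\end{equation}
are $F$-equivariant. Inner automorphisms act trivially on cohomology, and Levi
subgroups are conjugate. So, after composing $F$ with an inner automorphism of
$\cG$, we may assume that it fixes a Levi subgroup pointwise and acts on the
left-hand side through $\uu$ alone.

Since (\ref{eqn:comparison}) is an isomorphism when $j=1$, the space $H^1(\uu)$
has weight $1$. The dual of the $i$th graded quotient of the lower central series
of $\uu$ therefore has weight $i$. It follows that the weight $j$ part of the
space of $j$-cochains of $\uu$ is $\Lambda^jH^1(\uu)$. As $H^j(X,W)$ is pure, the
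image of (\ref{eqn:comparison}) consists of decomposable classes. The result
follows because $\Ghat\to G$ factors through $\cG$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:profinite}]
The group $\varinjlim H^1(X',\F_\ell)$ always vanishes. Suppose that $\varinjlim
H^j(X',\F_\ell)$ also vanishes for $2\le j\le g-2$. By d\'evissage and the
Hochschild--Serre spectral sequence,
$$
H^j(\Ghat,A)\to H^j(X,A)
$$
is then bijective for $j\le g-2$ and injective for $j=g-1$, for every finite
$\Ghat$-module $A$ of $\ell$-power order. In particular, these groups are finite.
Passing to inverse limits and inverting $\ell$, we see that the same assertions
hold with coefficients in each $\Sp(H)$-module. Lemma~\ref{lem:profinite} now
implies that $\hat\xi$ is decomposable, a contradiction.
\end{proof}

\section{Speculation}

By Theorem~\ref{thm:subvariety}, if some finite index subgroup of $\G_{g,n}$ is
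K\"ahler, then a finite covering of $\M_g$ contains a compact subvariety of
dimension $\ge 2$ with full monodromy. We do not know whether such subvarieties
exist for any $g\ge 4$. Any improvement of Diaz's bound for subvarieties with
full monodromy would improve Theorem~\ref{thm:main} by the same amount.

It is notable that the two halves of this paper arrive at the same degree for
apparently different reasons. In the first, $g-2$ is Diaz's bound. In the second,
it is the number of the vectors $x_k$. We expect that no obstruction of the second
kind occurs in lower degree.

\begin{conjecture}
If $\mathbb{V}$ is a polarized variation of $\Z$-Hodge structure of weight $w$
over $\M_\D$, then $H^j(\M_\D,\mathbb{V}_\Q)$ is pure of weight $j+w$ for all $j\le
g-2$.
\end{conjecture}

This is also the range in which Gaifullin \cite{gaifullin} has proved that the
homology of the Torelli group is finitely generated. If the conjecture is true,
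then weights alone cannot improve on the degree $g-1$ of
Theorem~\ref{thm:massey}.

\end{document}
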